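\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[left=3cm,right=3cm,top=3.5cm,bottom=3.5cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\vr}{\varrho}
\newcommand{\vu}{\mathbf u}
\newcommand{\vm}{\mathbf m}
\newcommand{\vw}{\mathbf w}
\newcommand{\vg}{\mathbf g}
\newcommand{\vf}{\mathbf f}
\newcommand{\ve}{\mathbf e}
\newcommand{\vphi}{\boldsymbol\phi}
\newcommand{\ep}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\esssup}{\operatorname*{ess\,sup}}
\newcommand{\D}{\mathrm d}
\newcommand{\dx}{\,\mathrm dx}
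\newcommand{\dt}{\,\mathrm dt}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\DD}{\mathbb D}
\newcommand{\OO}{\mathcal O}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\ind}{\mathbf 1}
\newcommand{\loc}{\mathrm{loc}}


\begin{document}

\title[Energy cascade for the stochastic compressible Navier--Stokes system]{Weak anomalous dissipation and energy cascade for the stochastic compressible Navier--Stokes system with constant kinematic viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a barotropic gas with constant kinematic viscosity $\nu$, enclosed in a square or a cube with slip walls and driven by a white-in-time force that does not depend on $\nu$. The adiabatic exponent is arbitrary in the physical range $1\le\gamma\le1+\frac2d$, $d=2,3$. We construct statistically stationary weak solutions and prove that every solution in the class so obtained has mean kinetic energy $O(\nu^{-\theta})$, with an explicit $\theta\in[\frac13,\frac23]$. Thus weak anomalous dissipation, which is a hypothesis in the rigorous derivations of the laws of turbulence, holds for this system. For smooth forces satisfying a mild nondegeneracy condition we deduce a direct energy cascade: the mean energy flux is asymptotic to the mean input over a range of scales whose width grows like a power of $1/\nu$. If the Mach number grows sufficiently fast as $\nu\to0$, the kinetic energy remains bounded.
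\end{abstract}

\keywords{Navier--Stokes system, compressible fluid, stochastic forcing, stationary solution, anomalous dissipation, energy cascade}

\maketitle

\section{Introduction}

Stationary solutions of randomly forced fluid equations are the mathematical model of sustained turbulence. Once they are known to exist, the central question is how they dispose of the injected energy when the viscosity $\nu$ is small. Kolmogorov's theory asserts that the nonlinearity carries this energy to small scales with a constant flux.

For the three-dimensional incompressible system, stationary solutions were constructed by Flandoli and G\k{a}tarek \cite{FG}. Their mean kinetic energy is $O(\nu^{-1})$. The same is true for the stochastic heat equation, so this bound says nothing about turbulence. Bedrossian, Coti Zelati, Punshon-Smith and Weber \cite{BCPW} showed that the improvement to $o(\nu^{-1})$, which they call \emph{weak anomalous dissipation}, already implies the $4/5$ law. They posed the existence of solutions with this property as an open problem. To our knowledge it is still open for a fixed additive noise. Positive results are available for the Burgers equation \cite{BK} and for passive scalars \cite{BBP}. There are also deterministic examples of anomalous dissipation in which the force is designed for the purpose and depends on $\nu$, see \cite{BD}.

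For compressible fluids the theory began with Breit, Feireisl, Hofmanov\'a and Maslowski \cite{BFHM}. They constructed stationary solutions in a cube with slip walls, for constant viscosity coefficients and $\gamma>\frac32$. Invariant measures in one space dimension were obtained in \cite{CGT} and, for capillary fluids, in \cite{DPS}. These works concern a fixed viscosity. Flux laws for compressible turbulence were derived by Aluie \cite{Al} and by Drivas and Eyink \cite{DE}, but they assume bounds on the solutions that are uniform in the viscosity.

In this paper we prove weak anomalous dissipation and the constancy of the flux, with no hypothesis on the size or the regularity of the flow as $\nu\to0$, for the system
\begin{align}
\D\vr+\Div(\vr\vu)\dt&=0,\label{i1}\\
\D(\vr\vu)+\Div(\vr\vu\otimes\vu)\dt+\nabla p(\vr)\dt&=\nu\Div(\vr\,\DD\vu)\dt+\vr\sum_{k\ge1}\vg_k(x)\,\D W_k\label{i2}
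\end{align}
in the container of \cite{BFHM}. Here $\vr$ is the density, $\vu$ is the velocity, $\DD\vu=\frac12(\nabla\vu+\nabla^t\vu)$, and
\begin{equation}\label{i3}
p(\vr)=a\vr^\gamma,\qquad a>0,\qquad 1\le\gamma\le1+\tfrac2d,\qquad d\in\{2,3\},\qquad 0<\nu\le1 .
\end{equation}
The range of $\gamma$ contains the isothermal gas, air, the monatomic gas and the viscous shallow water equations. The viscous stress corresponds to a constant \emph{kinematic} viscosity. For this stress, deterministic weak solutions were obtained in \cite{VY,LX,LV}, building on the entropy of Bresch and Desjardins \cite{BrD1}. The stochastic initial value problem is studied in \cite{BDZ,LZ}. We know of no earlier construction of stationary solutions for $d\ge2$.

We prove three results. First, stationary solutions exist (Theorem \ref{T1}). Second, all of them, within the class of Definition \ref{D1}, satisfy a bound on the third moment of the velocity (Theorem \ref{T2}). For the isothermal gas it reads
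\[
\E\int\vr|\vu|^3\dx\le C\Big(\ep+\nu^3+a\sqrt{\ep/\nu}\Big),
\]
where $\ep$ is the mean energy input. The kinetic energy is then $O(\nu^{-1/3})$. Third, the mean energy flux is asymptotic to $\ep$ in an inertial range (Theorem \ref{T3}). This appears to be the first proof of weak anomalous dissipation, and of a direct energy cascade, for a multidimensional compressible Navier--Stokes system.

The mechanism is simple. A fluid particle that moves fast in a bounded container must be turned around, and only the pressure can turn it. In an incompressible fluid the pressure is a Lagrange multiplier and can be as large as needed. In a gas a large pressure requires a large density. Since the mass is fixed, this forces large density gradients, and those are paid for by the dissipation of the Bresch--Desjardins entropy. To make the argument quantitative we test the momentum equation with $x_i|u_i|\,\ve_i$. The normal stress on the walls, over which we have no control, drops out because this multiplier vanishes there. Multipliers that gain a power of the velocity are known from one-dimensional gas dynamics \cite{LPT,CP}. Renormalization of the momentum equation in the velocity is due to Lacroix-Violet and Vasseur \cite{LV}.

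The same estimate supplies the compactness of the kinetic energy needed to construct solutions. The construction starts from a finite-dimensional system whose unknowns are the density and the mass flux, and in which the equation for the \emph{velocity} is projected. A similar device is used in the mixed finite element method of Egger \cite{Eg}. We observe that it preserves the Bresch--Desjardins identity exactly, so that no regularization of high order is needed.

Let us also say what is not proved. At a fixed Mach number we obtain a power improvement of the bound $O(\nu^{-1})$, and not the bound $O(1)$ that is expected. The latter is obtained only in a hypersonic regime. Moreover, our argument does not cover the constant dynamic viscosity of \cite{BFHM}, whose dissipation does not control the concentration of the density.

Section \ref{S2} contains the setting and the main results. The finite-dimensional system is studied in Section \ref{S3}, and the approximation parameters are removed in Sections \ref{S4} and \ref{S5}. Section \ref{S6}, which can be read independently of Sections \ref{S3}--\ref{S5}, treats the regime $\nu\to0$.

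\section{Mathematical framework}\label{S2}

\subsection{Boundary conditions}

The gas has total mass one and occupies $\OO=(0,1)^d$. We write $\Gamma_i=\partial\OO\cap\{x_i\in\{0,1\}\}$ and impose the complete slip conditions
\begin{equation}\label{bc}
\vu\cdot\mathbf n=0,\qquad [\vr\,\DD\vu\,\mathbf n]_{\rm tan}=0\qquad\text{on }\partial\OO .
\end{equation}
A vector field $\vphi$ is called \emph{tangential} if $\phi_i=0$ on $\Gamma_i$ for each $i$.

As in \cite{BFHM}, functions on $\OO$ are extended by reflection to the torus $\T^d=(\R/2\mathbb Z)^d$. Densities are even in every variable. The $i$-th component of a vector field is odd in $x_i$ and even in the other variables. Tangential fields of class $H^1(\OO)$ are exactly those whose extension belongs to $H^1(\T^d)$. Spatial integrals without a specified domain are taken over $\OO$, and $\DD_i\vu$ denotes the $i$-th row of $\DD\vu$.

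\subsection{Stochastic setting}

The $W_k$ are independent Wiener processes on a stochastic basis $(\Omega,\mathfrak F,(\mathfrak F_t)_{t\ge0},\mathbb P)$ with a complete right-continuous filtration. We regard $W=(W_k)_{k\ge1}$ as a continuous process in the Hilbert space $\mathfrak U_0=\{(\alpha_k):\sum k^{-2}\alpha_k^2<\infty\}$. We assume throughout that
\begin{equation}\label{noise}
\vg_k\in L^\infty(\OO;\R^d),\qquad G:=\sum_k\|\vg_k\|_{L^\infty}^2<\infty,
\end{equation}
and we set $Q=\sum_k|\vg_k|^2$. The mean value of a stationary random field $F$, and the mean energy input, are
\[
\av{F}=\E\int_0^1\!\!\int F\dx\dt,\qquad \ep=\tfrac12\av{\vr Q}\le\tfrac12G .
\]
If $Q$ is constant, then $\ep=Q/2$ does not depend on the solution or on $\nu$. An example is the random shaking of the container, $\vg_k=\ve_k$ for $k\le d$ and $\vg_k=0$ for $k>d$.

Let $\mathcal S_\tau$ denote the time shift. A pair $[Y,W]$ is \emph{stationary} if the law of $[\mathcal S_\tau Y,\mathcal S_\tau W-W(\tau)]$ on $L^1_\loc([0,\infty);L^1(\OO))\times C([0,\infty);\mathfrak U_0)$ does not depend on $\tau\ge0$.

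\subsection{Main results}

We say that $(\varphi,\psi)$ is \emph{$i$-admissible} if $\varphi\in C^2(\R)$, $\varphi(0)=0$, the derivatives $\varphi'$ and $\varphi''$ are bounded, $\psi\in C^1(\overline\OO)$, and $\varphi'(0)\psi=0$ on $\Gamma_i$. The last condition means that the multiplier $\varphi'(u_i)\psi\,\ve_i$ is tangential.

\begin{Definition}\label{D1}
A \emph{suitable stationary solution} of \eqref{i1}, \eqref{i2}, \eqref{bc} consists of a stochastic basis, a Wiener process $W$ and progressively measurable $\vr$, $\vu$ with the following properties.
\begin{enumerate}[(i)]
\item $[(\vr,\vr\vu),W]$ is stationary, $\vr\ge0$, $\int\vr\dx=1$, $\vu=0$ on $\{\vr=0\}$, and $\av{\vr|\vu|^2}<\infty$.
\item We have $\vr^{\gamma/2}\in L^2(\Omega\times(0,1);H^1(\OO))$. There is a matrix field $\nabla\vu$, vanishing on $\{\vr=0\}$, with the following property. For all $f\in C^1_c(0,\infty)$ and $\chi\in C^1_b(\R)$ with $\chi(0)=0$, and for a.e.\ $(\omega,t)$, the function $f(\vr)\chi(u_i)$ belongs to $H^1(\OO)$, vanishes on $\Gamma_i$, and
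\[
\nabla\big(f(\vr)\chi(u_i)\big)=\chi(u_i)\nabla f(\vr)+f(\vr)\chi'(u_i)\nabla u_i .
\]
\item For all $\psi\in C^1(\overline\OO)$ and all tangential $\vphi\in C^1(\overline\OO;\R^d)$, almost surely in $\mathcal D'(0,\infty)$,
\begin{align*}
\D\int\vr\psi\dx&=\int\vr\vu\cdot\nabla\psi\dx\dt,\\
\D\int\vr\vu\cdot\vphi\dx&=\int\big(\vr\vu\otimes\vu+p(\vr)\mathbb I-\nu\vr\,\DD\vu\big):\nabla\vphi\dx\dt+\sum_k\int\vr\vg_k\cdot\vphi\dx\,\D W_k .
\end{align*}
\item The energy and entropy inequalities hold in the mean:
\begin{equation}\label{diss}
\nu\av{\vr|\DD\vu|^2}\le\ep,\qquad \nu\av{\vr|\nabla\vu|^2+\tfrac{4a}\gamma|\nabla\vr^{\gamma/2}|^2}\le2\ep .
\end{equation}
\item The renormalized momentum balance holds in the mean: for every $i$ and every $i$-admissible pair,
\begin{equation}\label{ren}
\Big|\av{\vr\varphi(u_i)\vu\cdot\nabla\psi-\varphi'(u_i)\psi\,\partial_ip(\vr)-\nu\vr\varphi'(u_i)\DD_i\vu\cdot\nabla\psi}\Big|\le3\ep\|\varphi''\|_\infty\|\psi\|_\infty .
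\end{equation}
\end{enumerate}
\end{Definition}

\begin{Remark}
Condition (ii) gives a meaning to the velocity gradient and to the impermeability condition in the presence of vacuum. It determines $\nabla\vu$ uniquely. The pressure gradient $\nabla p(\vr)=2a\vr^{\gamma/2}\nabla\vr^{\gamma/2}$ is integrable. Conditions (iv) and (v) are the averaged forms of what It\^o's formula gives for smooth solutions. They play the role of the mean energy inequality in \cite{BCPW}.
\end{Remark}

Let $P\ge0$ be the pressure potential, defined by $P''(r)=p'(r)/r$ and $P(1)=P'(1)=0$.

\begin{Theorem}\label{T1}
Assume \eqref{i3} and \eqref{noise}. Then there exists a suitable stationary solution. It can be chosen so that $\E\esssup_{t\in(0,T)}\int(\vr|\vu|^2+P(\vr))\dx<\infty$ for every $T>0$.
\end{Theorem}

The remaining results involve the exponents
\[
n=d(\gamma-1)\in[0,2],\qquad \theta=\frac{3n+2}{3n+6}\in\Big[\frac13,\frac23\Big],\qquad \kappa=\frac{2(3n+2)}{(n+1)(3n+14)}<\frac13 .
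\]
The last inequality is equivalent to $3n^2-n+2>0$.

\begin{Theorem}\label{T2}
Assume \eqref{i3} and \eqref{noise}. Every suitable stationary solution satisfies
\begin{equation}\label{main}
\av{\vr|\vu|^3}\le C\bigg[\ep+\nu^3+a\Big(\frac\ep\nu\Big)^{\frac12}\Big(1+\frac{\ep}{a\nu}\Big)^{\frac n{n+2}}\bigg],
\end{equation}
where $C$ depends only on $d$ and $\gamma$.
\end{Theorem}

Since $\av{\vr|\vu|^2}\le\av{\vr|\vu|^3}^{2/3}$ and $\ep\le G/2$, we obtain the following at once.

\begin{Corollary}\label{C1}
Fix the force and consider any family of suitable stationary solutions with $\nu\to0$.
\begin{enumerate}[(a)]
\item If $a$ is fixed, then $\av{\vr|\vu|^2}\le C\nu^{-\theta}$. In particular, $\nu\av{\vr|\vu|^2}\to0$.
\item If $a\le\nu^{(3n+2)/4}$, then $\av{\vr|\vu|^3}\le C$.
\end{enumerate}
\end{Corollary}

When $Q$ is a positive constant, (b) is the zeroth law of turbulence in its strong form: the input is fixed and the kinetic energy stays bounded.

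To state the flux law we use the density-weighted filtering of \cite{Al}. Let $K(x)=c\exp(-\sqrt{1+|x|^2})$, normalized so that $\int_{\R^d}K\dx=1$, and let $K_\ell=\ell^{-d}K(\cdot/\ell)$. For functions extended by reflection and periodicity to $\R^d$, put
\[
\overline f=K_\ell*f,\qquad\widetilde f=\overline{\vr f}/\overline\vr,\qquad
\tau_\ell=\overline{\vr\vu\otimes\vu}-\overline\vr\,\widetilde\vu\otimes\widetilde\vu,\qquad\pi_\ell=\overline{p(\vr)}-p(\overline\vr)\ge0 .
\]
The \emph{energy flux} through the scale $\ell$ is
\[
\Pi_\ell=-\tau_\ell:\nabla\widetilde\vu-\pi_\ell\Div\widetilde\vu .
\]
Its integral is the rate at which the inviscid terms remove energy from the filtered flow, see \eqref{resolved}. We also set
\[
s_\ell(x)=\int_{\R^d}K_\ell(x-y)\vr(y)|\vu(y)-\widetilde\vu(x)|^3\,\D y .
\]
Its mean is a third-order structure function. Finally, $\mathcal V$ denotes the set of vertices of $\OO$.

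\begin{Theorem}\label{T3}
Assume \eqref{i3}, and let the $\vg_k$ be tangential with $\sum_k\|\vg_k\|^2_{W^{1,\infty}}<\infty$. The following statements hold for every suitable stationary solution and every $\ell\in(0,1]$, with positive constants independent of $\nu$, $\ell$ and the solution.
\begin{enumerate}[(a)]
\item $|\av{\Pi_\ell}-\ep|\le C\big(\ell^2+\nu^{(1-\theta)/2}\ell^{-1}\big)$.
\item Suppose in addition that
\begin{equation}\label{nondeg}
Q(x)\ge c_0\dist(x,\mathcal V)^2\quad\text{in }\OO\quad\text{for some }c_0>0 .
\end{equation}
Then $\ep\ge c\nu^\kappa$, $\nu\av{\vr|\vu|^2}\le C\nu^{1/3}\ep$, and
\begin{equation}\label{flux}
\Big|\frac{\av{\Pi_\ell}}{\ep}-1\Big|\le C\Big(\frac{\ell^2}{\ep}+\frac{\nu^{1/6}}{\ell}\Big).
\end{equation}
Hence $\av{\Pi_\ell}/\ep\to1$ as $\nu\to0$ in the range $\nu^{1/6}\ll\ell\ll\sqrt\ep$, which always contains the nonempty range $\nu^{1/6}\ll\ell\ll\nu^{\kappa/2}$.
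\item Whenever $\av{\Pi_\ell}\ge\ep/2$, we have $\big\langle s_\ell+\pi_\ell^{3/2}\,\overline\vr^{\,-1/2}\big\rangle\ge c\,\ep\ell$. In particular $\av{s_\ell}\ge c\,\ep\ell$ if $\gamma=1$.
\end{enumerate}
\end{Theorem}

\begin{Remark}
Continuous tangential fields vanish at the vertices, so \eqref{nondeg} is the strongest lower bound compatible with the Lipschitz condition. It holds as soon as the family $(\vg_k)$ contains the $d$ fields $\sin(\pi x_j)\ve_j$. No bracket condition is required. The lower bound on $\ep$ in (b) is needed because the mass might accumulate near the vertices, where the force is weak.
\end{Remark}

\begin{Remark}
Both the walls and the compressibility are essential. Let $z$ be a stationary Ornstein--Uhlenbeck process with a damping rate proportional to $\nu$. On the torus without reflection symmetry, $\vr=1$ and $\vu=z(t)\sin(\pi x_2)\ve_1$ solve \eqref{i1}, \eqref{i2} with $\vg_1=\sin(\pi x_2)\ve_1$. In $\OO$, the field $\vu=z(t)\vg_1$ with $\vg_1=\nabla^\perp(\sin\pi x_1\sin\pi x_2)$ solves the \emph{incompressible} system. In both cases the energy is of order $\nu^{-1}$. By Corollary \ref{C1}, the second force cannot store this much energy in a gas, however small the fixed Mach number is. This agrees with the observation in \cite{FK} that compressibility arrests the growth of large vortices in two dimensions.
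\end{Remark}

\section{Basic finite-dimensional approximation}\label{S3}

In Sections \ref{S3}--\ref{S5} the quantities $\nu$, $a$ and $(\vg_k)$ are fixed, and constants may depend on them.

\subsection{Approximate field equations}

For $\delta\in(0,1)$ set
\[
\eta=\tfrac12e^{-2/\delta},\qquad\sigma=\delta^2e^{-2/\delta}.
\]
For $r>\eta$ define
\[
z(r)=\Big(\frac1{r-\eta}-\frac1\eta\Big)_+,\qquad B=z^8,\qquad P_\delta(r)=P(r)+\delta(r\log r-r+1)+B(r).
\]
The barrier $B$ is a version of the cold pressure of \cite{BrD2}. It is convex and vanishes for $r\ge2\eta$. On $(\eta,2\eta)$ we have $z'=-(z+1/\eta)^2$. With $F=z^4$ this gives
\begin{equation}\label{barrier}
B=F^2,\qquad (F')^2\le B''\le C_\delta(1+F^{5/2}),\qquad|B'|\le C_\delta(1+F^{9/4}).
\end{equation}

Let $X_N$ and $V_N$ be the spaces of scalar and vector trigonometric polynomials of degree at most $N$ on $\T^d$ having the symmetries of a density and of a velocity, respectively. Then $\nabla X_N\subset V_N$ and $\Div V_N\subset X_N$. Let $\mathcal P_N$ be the $L^2$-orthogonal projection onto $V_N$. We look for $\vr\in X_N$ and $\vm\in V_N$ such that, with $\vu=\vm/\vr$,
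\begin{equation}\label{gal}
\partial_t\vr+\Div\vm=0,\qquad\D\mathcal P_N\vu+\mathcal P_N\mathcal F\dt=\sum_k\mathcal P_N\vg_k\,\D W_k,
\end{equation}
where
\begin{equation}\label{F}
\mathcal F=\vu\cdot\nabla\vu+\nabla\big(P_\delta'(\vr)-\sigma\Delta\vr\big)-\frac\nu\vr\Div(\vr\,\DD\vu)+\delta\vu .
\end{equation}
For $\vr>0$ the map $\vm\mapsto\vw:=\mathcal P_N(\vm/\vr)$ is symmetric and positive definite on $V_N$. Hence \eqref{gal} is a stochastic differential equation with locally Lipschitz drift and additive noise on
\[
\mathcal R_N=\Big\{(\vr,\vw)\in X_N\times V_N:\ \int\vr\dx=1,\ \min\vr>\eta\Big\}.
\]

\subsection{Basic energy estimates}

Define
\begin{align*}
\mathcal E&=\int\Big[\tfrac12\vr|\vu|^2+P_\delta(\vr)+\tfrac\sigma2|\nabla\vr|^2\Big]\dx,\\
\mathcal H&=\mathcal E+\int\Big[\tfrac12\vr|\vu+\nu\nabla\log\vr|^2+P_\delta(\vr)+\tfrac\sigma2|\nabla\vr|^2\Big]\dx,\\
\mathcal D&=\int\Big[\nu\vr|\nabla\vu|^2+\frac{4a\nu}\gamma|\nabla\vr^{\gamma/2}|^2+\nu B''(\vr)|\nabla\vr|^2+\frac{\nu\delta}2\frac{|\nabla\vr|^2}\vr+\nu\sigma|\Delta\vr|^2+\delta\vr|\vu|^2\Big]\dx .
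\end{align*}

\begin{Proposition}\label{P31}
Every local solution of \eqref{gal} satisfies
\begin{align}
\D\mathcal E+\nu\int\vr|\DD\vu|^2\dx\dt&\le\frac12\int\vr Q\dx\dt+\sum_k\int\vm\cdot\vg_k\dx\,\D W_k,\label{en}\\
\D\mathcal H+\mathcal D\dt&\le\int\vr Q\dx\dt+\D M,\label{ent}
\end{align}
where $M$ is a local martingale whose quadratic variation grows at a rate at most $C\mathcal H$. Moreover,
\begin{equation}\label{coer}
\mathcal H\le C_\delta(1+\mathcal D)^2\quad\text{on }\mathcal R_N,
\end{equation}
with $C_\delta$ independent of $N$.
\end{Proposition}

\begin{proof}
The kinetic energy is a smooth function on $\mathcal R_N$, quadratic in $\vw$, and
\[
\mathcal K(\vr,\vw):=\frac12\int\vr|\vu|^2\dx=\max_{\vm'\in V_N}\int\Big[\vm'\cdot\vw-\frac{|\vm'|^2}{2\vr}\Big]\dx .
\]
The maximum is attained at $\vm$. Thus the derivatives of $\mathcal K$ with respect to $\vw$ and $\vr$ are represented by $\vm$ and $\frac12|\vu|^2$. The It\^o correction is $\ep_N:=\sum_k\mathcal K(\vr,\mathcal P_N\vg_k)$. Maximizing pointwise, we see that $\ep_N\le\frac12\int\vr Q\dx$. Since $\vm\in V_N$,
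\[
\D\mathcal K=\Big(\int\big[-\vm\cdot\mathcal F-\tfrac12|\vu|^2\Div\vm\big]\dx+\ep_N\Big)\dt+\sum_k\int\vm\cdot\vg_k\dx\,\D W_k .
\]
The convective term cancels with $\frac12|\vu|^2\Div\vm$. The continuity equation holds exactly, so the gradient term in $\mathcal F$ produces the derivative of the potential energy. We obtain
\begin{equation}\label{en2}
\D\mathcal E+\int\big[\nu\vr|\DD\vu|^2+\delta\vr|\vu|^2\big]\dx\dt=\ep_N\dt+\sum_k\int\vm\cdot\vg_k\dx\,\D W_k,
\end{equation}
which implies \eqref{en}.

Next let $\mathcal C=\int\vu\cdot\nabla\vr\dx$ and $\mathcal I=\frac12\int\vr|\nabla\log\vr|^2\dx$, so that $\mathcal H=2\mathcal E+\nu\mathcal C+\nu^2\mathcal I$. Both $\nabla\vr$ and $\nabla\partial_t\vr$ belong to $V_N$. Therefore $\mathcal C=\int\vw\cdot\nabla\vr\dx$ and
\[
\D\mathcal C=-\int\big[\mathcal F\cdot\nabla\vr+\vu\cdot\nabla\Div(\vr\vu)\big]\dx\dt+\sum_k\int\vg_k\cdot\nabla\vr\dx\,\D W_k .
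\]
Integration by parts gives
\[
-\int\big[(\vu\cdot\nabla\vu)\cdot\nabla\vr+\vu\cdot\nabla\Div(\vr\vu)\big]\dx=\int\vr\,\nabla\vu:\nabla^t\vu\dx=\int\vr\big(2|\DD\vu|^2-|\nabla\vu|^2\big)\dx .
\]
The viscous term contributes $-\nu\int\vr\,\DD\vu:\nabla^2\log\vr\dx$ to the drift of $\mathcal C$. On the other hand, the continuity equation yields
\[
\frac{\D\mathcal I}{\D t}=-\int\vr\big[\nabla\Div\vu\cdot\nabla\log\vr+\nabla\vu:(\nabla\log\vr\otimes\nabla\log\vr)\big]\dx=\int\vr\,\DD\vu:\nabla^2\log\vr\dx .
\]
Consequently, the drift of $\mathcal C+\nu\mathcal I$ equals
\[
\int\big[2\vr|\DD\vu|^2-\vr|\nabla\vu|^2-P_\delta''(\vr)|\nabla\vr|^2-\sigma|\Delta\vr|^2-\delta\vu\cdot\nabla\vr\big]\dx .
\]
We multiply this by $\nu$, add twice \eqref{en2}, and use
\[
\delta\nu|\vu||\nabla\vr|\le\delta\vr|\vu|^2+\frac{\nu\delta}4\frac{|\nabla\vr|^2}\vr .
\]
This proves \eqref{ent} with $\D M=\sum_k\int\vr(2\vu+\nu\nabla\log\vr)\cdot\vg_k\dx\,\D W_k$. The bound on the quadratic variation follows from the Cauchy--Schwarz inequality.

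We turn to \eqref{coer}. We have $\|\vr\|_{H^2}^2\le C_\delta(1+\mathcal D)$ and $\gamma\le2$. Hence all terms of $\mathcal H$ other than the barrier are bounded by $C_\delta(1+\mathcal D)$. The function $F(\vr)$ vanishes on $\{\vr\ge\frac12\}$. This set carries at least half of the mass, so its measure is at least $(4\|\vr\|_{L^2}^2)^{-1}$. By Poincar\'e's inequality and \eqref{barrier},
\[
\int B(\vr)\dx\le C\|\vr\|_{L^2}^2\|\nabla F(\vr)\|_{L^2}^2\le C_\delta(1+\mathcal D)^2 .\qedhere
\]
\end{proof}

\subsection{Approximate invariant measures}

\begin{Proposition}\label{P32}
System \eqref{gal} has a stationary solution $[\vr_N,\vu_N]$ such that
\begin{equation}\label{statN}
\nu\av{\vr_N|\DD\vu_N|^2}\le\tfrac12\av{\vr_NQ},\qquad\E\mathcal D\le\av{\vr_NQ}.
\end{equation}
For each $T>0$ the random variables $\Lambda_{N,T}=\sup_{[0,T]}\mathcal H+\int_0^T\mathcal D\dt$ are bounded in probability, uniformly in $N$.
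\end{Proposition}

\begin{proof}
The positive elements of $X_N$ with mass one are uniformly Lipschitz. Since $B$ has a pole of order $8>d$, a bound on $\int B(\vr)\dx$ keeps $\min\vr$ away from $\eta$. So the sublevel sets of $\mathcal H$ are compact in $\mathcal R_N$. By \eqref{ent} the solutions are global, and they define a Feller process.

Start from $(\vr,\vw)=(1,0)$, where $\mathcal H=0$. By \eqref{ent}, $T^{-1}\E\int_0^T\mathcal D\dt\le G$. In view of \eqref{coer}, the time-averaged laws are tight. The Krylov--Bogoliubov theorem \cite[Theorem 3.1.1]{DZ} shows that their limit points are invariant. The inequalities \eqref{statN} hold for the time-averaged laws by \eqref{en} and \eqref{ent}. They pass to the limit because their left-hand sides are means of nonnegative continuous functions and their right-hand sides are means of bounded continuous functions.

For the stationary solution, \eqref{coer} and \eqref{statN} give $\E\sqrt{\mathcal H(0)}\le C_\delta$. Applying the Burkholder--Davis--Gundy inequality to \eqref{ent} on the event $\{\mathcal H(0)\le L\}$, we get $\E[\ind_{\{\mathcal H(0)\le L\}}\Lambda_{N,T}]\le C(L,T)$. These two bounds prove the last assertion.
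\end{proof}

\section{First limit procedure: $N\to\infty$}\label{S4}

\subsection{The regularized system}

We write \eqref{F} in the form $\mathcal F=-\Div\Sigma+\vf$, with
\[
\Sigma=\nu\DD\vu+\sigma\Delta\vr\,\mathbb I,\qquad\vf=\vu\cdot\nabla\vu-\nu\DD\vu\,\nabla\log\vr+\nabla P_\delta'(\vr)+\delta\vu .
\]

\begin{Proposition}\label{P41}
For each $\delta\in(0,1)$ there is a stationary, progressively measurable $[(\vr,\vu),W]$ with the following properties. Almost surely, $\vr>\eta$ a.e., $\int\vr\dx=1$, and for every $T>0$
\begin{gather*}
\vr\in L^\infty(0,T;H^1(\T^d))\cap L^2(0,T;H^2(\T^d)),\qquad\vu\in L^\infty(0,T;L^2(\T^d))\cap L^2(0,T;H^1(\T^d)),\\
\Sigma\in L^2((0,T)\times\T^d),\qquad\vf\in L^1((0,T)\times\T^d).
\end{gather*}
In the sense of distributions on $(0,\infty)\times\T^d$,
\begin{equation}\label{levB}
\partial_t\vr+\Div(\vr\vu)=0,\qquad\D\vu=(\Div\Sigma-\vf)\dt+\sum_k\vg_k\,\D W_k .
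\end{equation}
The inequalities \eqref{diss} hold and, with $C$ independent of $\delta$,
\begin{equation}\label{art}
\av{\delta\vr|\vu|^2+\delta|\nabla\vr|^2/\vr+\sigma|\Delta\vr|^2}\le C .
\end{equation}
\end{Proposition}

\begin{proof}
We first list the bounds, independent of $N$, that hold on the event $\{\Lambda_{N,T}\le L\}$. Since $\vr_N>\eta$, the functions $\vr_N$ and $\vu_N$ are bounded in the spaces named in the statement, and $\Sigma_N$ is bounded in $L^2$.

By \eqref{barrier}, $F(\vr_N)$ is bounded in $L^\infty_tL^2_x\cap L^2_tH^1_x\subset L^{10/3}_{t,x}$. Hence $B'(\vr_N)$ is bounded in $L^{40/27}_{t,x}$ and $\sqrt{B''(\vr_N)}$ is bounded in $L^{8/3}_{t,x}$. It follows that
\[
\nabla B'(\vr_N)=\sqrt{B''(\vr_N)}\cdot\sqrt{B''(\vr_N)}\,\nabla\vr_N\quad\text{is bounded in }L^{8/7}_{t,x}.
\]
The function $P_\delta''-B''$ is bounded on $(\eta,\infty)$, because $\gamma\le2$. So $\vf_N$ is bounded in $L^1_{t,x}$.

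The derivative $\partial_t\vr_N$ is bounded in $L^\infty_tW^{-1,3/2}_x$. The process $Z=\sum_k\vg_kW_k$ has H\"older continuous paths in $L^2$, and $\partial_t\mathcal P_N(\vu_N-Z)$ is bounded in $L^1_tH^{-3}_x$. Moreover, $\|\vu_N-\mathcal P_N\vu_N\|_{L^2}\le CN^{-1}\|\vu_N\|_{H^1}$. By the compactness theorem of Simon \cite{Si}, the laws of $(\vr_N,\vu_N)$ are tight on $L^2_\loc([0,\infty);H^1\times L^2)$.

We apply Lemma \ref{A3} to $(\vr_N,\vu_N,W)$ together with the sequence $(\Lambda_{N,T})_{T\in\mathbb N}$. On a new probability space all of these converge almost surely. In particular, $\sup_N\Lambda_{N,T}<\infty$ almost surely, so the bounds above give weak convergence for almost every $\omega$. By Fatou's lemma $B(\vr)$ is integrable, whence $\vr>\eta$ a.e.

Both $\vu_N$ and $\nabla\log\vr_N$ converge strongly in $L^2_{t,x}$, and $\nabla\vu_N$ converges weakly. This identifies the limits of the first two terms of $\vf_N$. The function $P_\delta'(\vr_N)$ converges in measure and is uniformly integrable, which identifies the third. We may now pass to the limit in \eqref{gal}, tested with a fixed trigonometric polynomial, and obtain \eqref{levB}. Finally, \eqref{diss} and \eqref{art} follow from \eqref{statN} by weak lower semicontinuity and Fatou's lemma, since $\av{\vr_NQ}\to\av{\vr Q}$.
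\end{proof}

\subsection{Renormalized momentum equation}

Fix $\chi_0\in C_c^\infty(-2,2)$ with $0\le\chi_0\le1$ and $\chi_0=1$ on $[-1,1]$. Put
\[
\beta(r)=\chi_0(\delta\log r),\qquad b(r)=r\beta(r).
\]
Then $|r\beta'(r)|\le C\delta$, and $\beta$ is supported in $(2\eta,e^{2/\delta})$, where the barrier vanishes. Below, $b$, $\beta$ and their derivatives are evaluated at $\vr$, while $\varphi$ and its derivatives are evaluated at $u_i$. We write $Q_i=\sum_kg_{k,i}^2$.

\begin{Proposition}\label{P42}
Let $[\vr,\vu,W]$ be given by Proposition \ref{P41}, and let $(\varphi,\psi)$ be $i$-admissible. Then
\begin{equation}\label{renB}
\begin{split}
\D\int b\varphi\psi\dx&=\int\big[b\varphi\,\vu\cdot\nabla\psi-\beta\varphi'\psi\,\partial_ip(\vr)-\nu b\varphi'\DD_i\vu\cdot\nabla\psi\big]\dx\dt\\
&\quad+\int b\varphi''\psi\big[\tfrac12Q_i-\nu\DD_i\vu\cdot\nabla u_i\big]\dx\dt+R\dt+\sum_k\int b\varphi'\psi g_{k,i}\dx\,\D W_k,
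\end{split}
\end{equation}
where $\E\int_0^1|R|\dt\le C(\varphi,\psi)\sqrt\delta$. Consequently,
\begin{equation}\label{renmean}
\Big|\av{b\varphi\,\vu\cdot\nabla\psi-\beta\varphi'\psi\,\partial_ip(\vr)-\nu b\varphi'\DD_i\vu\cdot\nabla\psi}\Big|\le3\ep\|\varphi''\|_\infty\|\psi\|_\infty+C(\varphi,\psi)\sqrt\delta .
\end{equation}
\end{Proposition}

\begin{proof}
The continuity equation shows that $\partial_t\vr\in L^2_tL^{3/2}_x$. So $b$ is bounded, $\nabla b\in L^2_{t,x}$, and
\[
\partial_tb=-\vu\cdot\nabla b-\vr b'\Div\vu\in L^2_tL^{3/2}_x .
\]
Mollify the second equation in \eqref{levB} with a radial kernel of width $h$, apply It\^o's formula to $b\varphi(u_i^h)$, multiply by $\psi$ and integrate over $\OO$. No boundary term arises when $\sum_j\partial_j\Sigma^h_{ij}$ is integrated by parts. Indeed, $\Sigma^h_{ij}$ is odd in $x_j$ and hence vanishes on $\Gamma_j$ for $j\ne i$, while on $\Gamma_i$ we have $\varphi'(u_i^h)\psi=\varphi'(0)\psi=0$.

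As $h\to0$, we have almost surely $\vu^h\to\vu$ in $L^2_tH^1_x$, $\Sigma^h\to\Sigma$ in $L^2_{t,x}$, and $\vf^h\to\vf$ in $L^1_{t,x}$. Since $b$, $\varphi'$ and $\varphi''$ are bounded, all terms converge. The result is that $\int b\varphi\psi\dx$ has the martingale part stated in \eqref{renB} and the drift
\[
\int\Big[\varphi\psi\,\partial_tb-\sum_j\Sigma_{ij}\partial_j(b\varphi'\psi)-b\varphi'\psi f_i+\tfrac12b\varphi''\psi Q_i\Big]\dx .
\]
We regroup the terms. Since $\vu$ is tangential and $b-\vr b'=-\vr^2\beta'$,
\[
\int\big[\varphi\psi\,\partial_tb-b\varphi'\psi\,\vu\cdot\nabla u_i\big]\dx=\int\big[b\varphi\,\vu\cdot\nabla\psi-\vr^2\beta'\varphi\psi\Div\vu\big]\dx .
\]
The two viscous terms combine through $\nabla b-b\nabla\log\vr=\vr\beta'\nabla\vr$. The gradient of $B'(\vr)$ vanishes a.e.\ on $\{\vr\ge2\eta\}$, so $b\,\partial_iP_\delta'(\vr)=\beta\,\partial_ip(\vr)+\delta\beta\,\partial_i\vr$. This gives \eqref{renB} with
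\[
R=-\int\Big[\vr^2\beta'\varphi\psi\Div\vu+\nu\vr\beta'\varphi'\psi\,\DD_i\vu\cdot\nabla\vr+\delta\beta\varphi'\psi\,\partial_i\vr+\delta b\varphi'\psi u_i+\sigma\Delta\vr\,\partial_i(b\varphi'\psi)\Big]\dx .
\]

The first four integrands are bounded by
\[
C\delta\big(\sqrt\vr+\sqrt\vr\,|\nabla\vu|\big)\big(\sqrt\vr\,|\vu|+|\nabla\vr|/\sqrt\vr\big).
\]
By \eqref{diss} and \eqref{art}, the mean of this expression is at most $C\sqrt\delta$. For the last integrand we use that $\vr\le e^{2/\delta}$ on the support of $b$, so that
\[
|\nabla(b\varphi'\psi)|\le Ce^{1/\delta}\big(\sqrt\vr+\sqrt\vr\,|\nabla\vu|+|\nabla\vr|/\sqrt\vr\big).
\]
Its mean is therefore at most $C\sqrt\sigma\,e^{1/\delta}\delta^{-1/2}=C\sqrt\delta$.

The random variable $\int b\varphi\psi\dx$ is integrable by \eqref{art}, and its expectation does not depend on time. Taking expectations in \eqref{renB} and using $\av{\vr(\frac12Q+\nu|\nabla\vu|^2)}\le3\ep$, we obtain \eqref{renmean}.
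\end{proof}

\section{Vanishing artificial pressure limit}\label{S5}

Let $[\vr_\delta,\vu_\delta]$ be the solutions of Proposition \ref{P41}, and write $b_\delta=b(\vr_\delta)$ and $\beta_\delta=\beta(\vr_\delta)$. In this section constants do not depend on $\delta$. From \eqref{diss}, Lemma \ref{A1} and $\gamma\le2$ we get
\begin{equation}\label{u1}
\av{\vr_\delta|\nabla\vu_\delta|^2+|\nabla\vr_\delta^{\gamma/2}|^2+\vr_\delta^{\gamma+2/d}+|\nabla\vr_\delta|+|\nabla p(\vr_\delta)|}\le C .
\end{equation}
Since $\beta=1$ on $[e^{-1/\delta},e^{1/\delta}]$, this implies $\av{\vr_\delta-b_\delta}\le Ce^{-2/(3\delta)}$. Together with \eqref{art} we obtain
\begin{equation}\label{u2}
\av{(\vr_\delta-b_\delta)(1+|\vu_\delta|)}\to0\quad\text{as }\delta\to0 .
\end{equation}
The bound \eqref{art} on the kinetic energy degenerates as $\delta\to0$. The walls provide a replacement.

\begin{Proposition}\label{P51}
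We have
\begin{equation}\label{u3}
\av{b_\delta|\vu_\delta|^2}\le C,\qquad\lim_{L\to\infty}\limsup_{\delta\to0}\av{b_\delta|\vu_\delta|^2\ind_{\{|\vu_\delta|>L\}}}=0 .
\end{equation}
\end{Proposition}

\begin{proof}
We omit the index $\delta$. Let $\varphi_1$ be smooth and odd, with $\varphi_1=0$ on $[-1,1]$, $0\le\varphi_1'\le1$, and $\varphi_1'(s)=1$ for $|s|\ge2$. For $L\ge1$ set $\varphi_L(s)=L\varphi_1(s/L)$. The pair $(\varphi_L,x_i)$ is $i$-admissible. Moreover $s\varphi_L(s)\ge0$ for all $s$, and $s\varphi_L(s)\ge s^2/2$ for $|s|\ge4L$. By \eqref{renmean}, the Cauchy--Schwarz inequality and \eqref{u1},
\begin{equation}\label{tail}
\av{bu_i^2\ind_{\{|u_i|\ge4L\}}}\le C\av{\beta(\vr+\vr^\gamma)\ind_{\{|u_i|>L\}}}^{1/2}+\frac CL+C_L\sqrt\delta .
\end{equation}
The choice $L=1$ proves the first assertion. It follows that $\av{b\ind_{\{|u_i|>L\}}}\le CL^{-2}$. Splitting according to whether $\vr\le L$ or $\vr>L$, we find
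\[
\av{\beta(\vr+\vr^\gamma)\ind_{\{|u_i|>L\}}}\le CL^{\gamma-3}+CL^{-2/d}.
\]
The second assertion now follows from \eqref{tail}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
We work along a sequence $\delta\to0$. Let $T_L(\vu)$ denote a smooth, odd, bounded truncation of each component of $\vu$, which leaves the values in $[-L,L]$ unchanged and does not increase absolute values.

\emph{Step 1: tightness.} We apply Lemma \ref{A2} to $\vr_\delta$ and to $b_\delta\vu_\delta$. By the continuity equation, \eqref{u2} and \eqref{u3}, the Fourier coefficients of $\vr_\delta$ are bounded in $L^1(\Omega;W^{1,1}(0,T))$.

For $b_\delta\vu_\delta$ we use \eqref{renB} with $\varphi(s)=s$ and $\psi=\phi_i$, where $\vphi$ is tangential. By \eqref{u1} and \eqref{u3}, the process $\int b_\delta\vu_\delta\cdot\vphi\dx$ is the sum of a term bounded in $L^1(\Omega;W^{1,1}(0,T))$ and a stochastic integral with a bounded integrand. So condition (a) of the lemma holds for both sequences.

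Condition (b) holds for $\vr_\delta$ by \eqref{u1}. To verify it for $b_\delta\vu_\delta$, choose $f\in C^1_c(0,\infty)$ with $0\le f(r)\le r$ and $f(r)=r$ on $[1/L,L]$. For small $\delta$ we have $\beta=1$ on the support of $f$. By \eqref{u1} and \eqref{u3},
\[
\lim_{L\to\infty}\limsup_{\delta\to0}\av{|b_\delta\vu_\delta-f(\vr_\delta)T_L(\vu_\delta)|}=0,\qquad\av{|\nabla(f(\vr_\delta)T_L(\vu_\delta))|^2}\le C(f,L).
\]
In view of \eqref{u2}, the laws of $(\vr_\delta,\vr_\delta\vu_\delta)$ are tight on $L^1_\loc([0,\infty);L^1(\OO))$.

\emph{Step 2: convergence.} By Lemma \ref{A3} we may assume that $(\vr_\delta,\vr_\delta\vu_\delta,W_\delta)$ converges almost surely to a stationary limit $(\vr,\mathbf q,W)$. Since $\vr_\delta>0$, the velocity $\vu_\delta$ is determined by these variables, and all previous identities and estimates remain valid on the new probability space. From now on convergence is understood on $\Omega\times(0,T)\times\OO$, for every $T$.

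Along a subsequence, $(\vr_\delta,\vr_\delta\vu_\delta)\to(\vr,\mathbf q)$ a.e. Set $\vu=\mathbf q/\vr$ on $\{\vr>0\}$ and $\vu=0$ elsewhere. Then $\vu_\delta\to\vu$ and $\beta_\delta\to1$ a.e.\ on $\{\vr>0\}$. By \eqref{u1} and Vitali's theorem, $\vr_\delta\to\vr$ in $L^\gamma$, and $\sqrt{b_\delta}\,T_L(\vu_\delta)\to\sqrt\vr\,T_L(\vu)$ in $L^2$ for each $L$. Proposition \ref{P51} then gives
\begin{equation}\label{strong}
\sqrt{b_\delta}\,\vu_\delta\to\sqrt\vr\,\vu\quad\text{in }L^2 .
\end{equation}
By \eqref{u2}, $\vr_\delta\vu_\delta\to\vr\vu$ in $L^1$, so $\mathbf q=\vr\vu$. This proves (i) in Definition \ref{D1}.

Passing to a further subsequence,
\begin{equation}\label{weak}
\nabla\vr_\delta^{\gamma/2}\rightharpoonup\nabla\vr^{\gamma/2},\qquad\sqrt{\vr_\delta}\,\nabla\vu_\delta\rightharpoonup\mathbb G\qquad\text{in }L^2 .
\end{equation}
Define $\nabla\vu=\mathbb G/\sqrt\vr$ on $\{\vr>0\}$ and $\nabla\vu=0$ elsewhere. Since $\av{\vr_\delta Q}\to\av{\vr Q}$, property (iv) follows by lower semicontinuity.

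Let $f$ and $\chi$ be as in (ii). The gradient of $f(\vr_\delta)\chi(u_{\delta,i})$ is a linear combination of the two fields in \eqref{weak}. The coefficients are bounded and converge a.e., also on $\{\vr=0\}$, because $f$ vanishes near zero. Hence $f(\vr_\delta)\chi(u_{\delta,i})$ converges weakly in $L^2(\Omega\times(0,T);H^1(\OO))$. The chain rule and the vanishing trace on $\Gamma_i$ pass to the limit, which proves (ii).

\emph{Step 3: the equations.} Let $(\varphi,\psi)$ be $i$-admissible. By \eqref{strong},
\[
b_\delta\varphi(u_{\delta,i})\vu_\delta\to\vr\varphi(u_i)\vu\quad\text{in }L^1 .
\]
By Vitali's theorem,
\[
\beta_\delta\varphi'(u_{\delta,i})\vr_\delta^{\gamma/2}\to\varphi'(u_i)\vr^{\gamma/2},\qquad\beta_\delta\varphi'(u_{\delta,i})\sqrt{\vr_\delta}\to\varphi'(u_i)\sqrt\vr\qquad\text{in }L^2 .
\]
Combined with \eqref{weak}, this shows that the three terms in the first line of \eqref{renB} converge weakly in $L^1$. So \eqref{renmean} yields (v).

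Now take $\varphi(s)=s$ and $\psi=\phi_i$ in \eqref{renB}, sum over $i$, and test with a function in $C_c^\infty(0,\infty)$. The stochastic integrals converge in probability by Lemma \ref{A3}. They are bounded in $L^2(\Omega)$, so they converge in $L^1(\Omega)$. The remainder tends to zero in $L^1(\Omega)$, and the other terms converge weakly in $L^1(\Omega)$. After an integration by parts in the pressure term we obtain the momentum equation in (iii). The continuity equation passes to the limit directly.

\emph{Step 4: pathwise bound on the energy.} Since $2\gamma-1\le\gamma+\frac2d$, estimate \eqref{u1} gives $\av{p(\vr_\delta)|\nabla\vu_\delta|}\le C$. Moreover,
\[
\frac{\D}{\D t}\int P(\vr_\delta)\dx=-\int p(\vr_\delta)\Div\vu_\delta\dx,\qquad\av{P(\vr_\delta)}\le C .
\]
Hence $\E\esssup_{(0,T)}\int P(\vr_\delta)\dx\le C_T$.

For the kinetic energy we use \eqref{renB} with $\psi=1$ and with even functions $\varphi_L$ such that $\varphi_L(0)=0$, $0\le\varphi_L''\le1$, $\varphi_L'$ is bounded, and $\varphi_L(s)\uparrow s^2/2$ as $L\to\infty$. After an integration by parts the pressure term becomes
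\[
\int p_\beta(\vr_\delta)\varphi_L''(u_{\delta,i})\,\partial_iu_{\delta,i}\dx,\qquad\text{where}\quad 0\le p_\beta(r):=\int_0^r\beta(s)p'(s)\,\D s\le p(r).
\]
Apart from $R$, the drift is thus bounded in $L^1(\Omega\times(0,T))$ uniformly in $L$ and $\delta$. The quadratic variation grows at a rate at most $C\int b_\delta|\vu_\delta|^2\dx$. By \eqref{u3} and Doob's inequality,
\[
\E\esssup_{(0,T)}\int b_\delta\varphi_L(u_{\delta,i})\dx\le C_T+C_{T,L}\sqrt\delta .
\]
We let $\delta\to0$ and then $L\to\infty$, and conclude by Fatou's lemma.
\end{proof}

\section{Vanishing viscosity limit}\label{S6}

In this section $[\vr,\vu,W]$ is an arbitrary suitable stationary solution, and $p=p(\vr)$. H\"older's inequality will often be applied with respect to the probability measure $\vr\dx\dt\,\D\mathbb P$ on $\OO\times(0,1)\times\Omega$.

\subsection{The third moment of the velocity}

\begin{proof}[Proof of Theorem \ref{T2}]
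Here constants depend only on $d$ and $\gamma$. Note that $\gamma+\frac2d=1+\frac{n+2}d$. Lemma \ref{A1}, \eqref{diss} and H\"older's inequality give
\begin{equation}\label{dens}
\av{\vr^{1+s/d}}\le C\Big(1+\frac\ep{a\nu}\Big)^{\frac s{n+2}}\qquad\text{for }0\le s\le n+2 .
\end{equation}
We have $p^2/\vr=a^2\vr^{1+2n/d}$ and $2n\le n+2$. Therefore
\begin{equation}\label{pw}
\av{p|\nabla\vu|}\le a\av{\vr^{1+2n/d}}^{1/2}\av{\vr|\nabla\vu|^2}^{1/2}\le Ca\Big(\frac\ep\nu\Big)^{\frac12}\Big(1+\frac\ep{a\nu}\Big)^{\frac n{n+2}} .
\end{equation}

For $j\in\mathbb N$ let $\varphi_j$ be the odd function with
\[
\varphi_j'(s)=\frac{s^2}{(j^{-2}+s^2)^{1/2}(1+j^{-2}s^2)^{1/2}} .
\]
Then $0\le\varphi_j'(s)\le\min(|s|,j)$, $|\varphi_j''|\le3$, and $s\varphi_j(s)\to\frac12|s|^3$ as $j\to\infty$. Since $\varphi_j'(0)=0$, the pair $(\varphi_j,x_i)$ is $i$-admissible. Inequality \eqref{ren} yields
\begin{equation}\label{vir}
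\av{\vr u_i\varphi_j(u_i)}\le\av{x_i\varphi_j'(u_i)\partial_ip}+\nu\av{\vr|\vu||\nabla\vu|}+9\ep .
\end{equation}

We next integrate by parts in the pressure term. Choose $f_m\in C^1_c(0,\infty)$ with $0\le f_m\le p$ and $|f_m'|\le Cp'$, such that $f_m\to p$ and $f_m'\to p'$ pointwise on $(0,\infty)$. By Definition \ref{D1}(ii), the function $x_if_m(\vr)\varphi_j'(u_i)$ belongs to $H^1(\OO)$ and vanishes on $\Gamma_i$. So the integral of its derivative with respect to $x_i$ is zero. The functions $p$, $|\nabla p|$ and $p|\nabla\vu|$ have finite means, and $\nabla p=0$ on $\{\vr=0\}$. Letting $m\to\infty$ we obtain, by dominated convergence,
\[
\av{x_i\varphi_j'(u_i)\partial_ip}=-\av{p\,\varphi_j'(u_i)}-\av{x_i\,p\,\varphi_j''(u_i)\partial_iu_i}\le3\av{p|\nabla\vu|}.
\]
We insert this into \eqref{vir}, let $j\to\infty$ using Fatou's lemma, and sum over $i$. The result is
\[
\av{\vr|\vu|^3}\le C\Big(\av{p|\nabla\vu|}+\sqrt{\nu\ep}\,\av{\vr|\vu|^2}^{1/2}+\ep\Big).
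\]
In particular, the left-hand side is finite. Since $\av{\vr|\vu|^2}^{1/2}\le\av{\vr|\vu|^3}^{1/3}$, Young's inequality allows us to replace the middle term by $C(\nu\ep)^{3/4}\le C(\ep+\nu^3)$. Together with \eqref{pw} this proves \eqref{main}.
\end{proof}

\subsection{The mean energy input}

From now on constants may depend on $a$ and on the force, but not on $\nu$, $\ell$ or the solution. Put $X=1+\ep/\nu$. Since $\frac12+\frac n{n+2}=\frac32\theta$, Theorem \ref{T2} and \eqref{dens} give
\begin{equation}\label{X}
\av{\vr|\vu|^3}\le CX^{3\theta/2},\qquad\av{\vr^{\gamma+2/d}}\le CX .
\end{equation}

\begin{Proposition}\label{P61}
If \eqref{nondeg} holds, then $\ep\ge c\nu^\kappa$ and $\nu\av{\vr|\vu|^2}\le C\nu^{1/3}\ep$.
\end{Proposition}

\begin{proof}
Since $Q>0$ in $\OO$, we have $\ep>0$. Take $\varphi(s)=s$ in \eqref{ren}, and let $\psi=\psi(x_i)$ with $\psi(0)=\psi(1)=0$. After an integration by parts,
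\[
\av{(\vr u_i^2+p-\nu\vr\,\partial_iu_i)\,\psi'(x_i)}=0 .
\]
So the mean flux of momentum through the planes $\{x_i={\rm const}\}$ is a constant $J_i$. By \eqref{diss}, $\nu\av{\vr|\nabla\vu|}\le\sqrt{2\nu\ep}\le\sqrt{2\ep}$. Hence, for every Borel set $I\subset(0,1)$,
\begin{equation}\label{J}
\big|\av{\ind_I(x_i)(\vr u_i^2+p)}-J_i|I|\big|\le\sqrt{2\ep}.
\end{equation}

First let $I=(\frac13,\frac23)$. By \eqref{nondeg}, $\av{\ind_I(x_i)\vr}\le C\ep$. H\"older's inequality and \eqref{X} yield
\[
\av{\ind_I(x_i)\vr u_i^2}\le C\ep^{1/3}X^\theta,\qquad\av{\ind_I(x_i)p}\le C\ep^{\frac2{n+2}}X^{\frac n{n+2}} .
\]
Now $\ep\le G/2$, $\frac2{n+2}\ge\frac12$ and $\frac n{n+2}\le\theta$. Using \eqref{J} for this interval and then for $I=(0,1)$, we conclude that
\begin{equation}\label{Jup}
J_i\le C\ep^{1/3}X^\theta,\qquad\av{\vr|\vu|^2}\le C\ep^{1/3}X^\theta .
\end{equation}

Next we show that a small input forces a large momentum flux. Let $r^2=4\ep/c_0$ and $A=\{x\in\OO:\dist(x,\mathcal V)\le r\}$. By \eqref{nondeg} and Chebyshev's inequality, $\av{\ind_A\vr}\ge\frac12$. Since $|A|\le Cr^d$, Jensen's inequality gives $\av{\ind_Ap}\ge cr^{-n}$. If $r<\frac12$, we apply \eqref{J} with $i=1$ and $I=(0,r]\cup[1-r,1)$ to get
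\[
cr^{-n}\le2rJ_1+\sqrt{2\ep}.
\]
Thus there is $\ep_0>0$, independent of $\nu$, such that $\ep\le\ep_0$ implies $J_1\ge c\ep^{-(n+1)/2}$. By \eqref{Jup} we then have
\[
X^\theta\ge c\,\ep^{-(3n+5)/6}.
\]
Decreasing $\ep_0$, we may assume that this forces $X\ge2$, and hence $X\le2\ep/\nu$. It follows that $\ep^{\theta+(3n+5)/6}\ge c\nu^\theta$. This is the bound $\ep\ge c\nu^\kappa$, because $\kappa=\theta/(\theta+\frac{3n+5}6)$. If $\ep>\ep_0$, the same bound is trivial.

In both cases $\ep/\nu\le X\le C\ep/\nu$. As $X\ge1$ and $\theta\le\frac23$, estimate \eqref{Jup} finally gives
\[
\av{\vr|\vu|^2}\le C\ep^{1/3}(\ep/\nu)^{2/3}=C\ep\,\nu^{-2/3}.\qedhere
\]
\end{proof}

\subsection{The energy flux}

\begin{proof}[Proof of Theorem \ref{T3}]
Since $K>0$ and the mass equals one, $\overline\vr$ is bounded above and below by positive constants depending on $\ell$. For each $x$ let $\mu_x$ be the probability measure $\overline\vr(x)^{-1}K_\ell(x-y)\vr(y)\,\D y$ on $\R^d$. Then $\widetilde\vu(x)$ is the mean of $\vu$ with respect to $\mu_x$, and $\tau_\ell(x)/\overline\vr(x)$ is its covariance. We have
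\[
\partial_j\widetilde\vu(x)=\frac1{\overline\vr(x)}\int_{\R^d}\partial_jK_\ell(x-y)\vr(y)\big(\vu(y)-\widetilde\vu(x)\big)\,\D y .
\]
As $|\nabla K_\ell|\le K_\ell/\ell$, it follows that
\begin{equation}\label{grad}
|\nabla\widetilde\vu(x)|\le\frac1\ell\int_{\R^d}|\vu-\widetilde\vu(x)|\,\D\mu_x,\qquad\int\overline\vr\,|\nabla\widetilde\vu|^2\dx\le\frac1{\ell^2}\int\vr|\vu|^2\dx .
\end{equation}
H\"older's and Young's inequalities now give the pointwise bound
\begin{equation}\label{Pi}
|\Pi_\ell|\le\frac C\ell\Big(s_\ell+\pi_\ell^{3/2}\,\overline\vr^{\,-1/2}\Big),
\end{equation}
which proves (c), since $\pi_\ell=0$ for $\gamma=1$. By Jensen's inequality and $\pi_\ell\le\overline p$,
\[
\av{s_\ell}\le8\av{\vr|\vu|^3},\qquad\big\langle\pi_\ell^{3/2}\,\overline\vr^{\,-1/2}\big\rangle\le a^{3/2}\big\langle\vr^{1+3n/(2d)}\big\rangle .
\]
Both quantities are finite, by Theorem \ref{T2} and \eqref{dens}. In particular $\av{|\Pi_\ell|}<\infty$.

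The equations in Definition \ref{D1}(iii) extend by reflection to $\T^d$. Filtering them, we find that $\overline\vr$ and $\overline\vr\,\widetilde\vu$ have versions that are It\^o processes in every space $H^s(\T^d)$, with
\begin{gather*}
\partial_t\overline\vr+\Div(\overline\vr\,\widetilde\vu)=0,\\
\D(\overline\vr\,\widetilde\vu)+\Div\Big(\overline\vr\,\widetilde\vu\otimes\widetilde\vu+\tau_\ell+(p(\overline\vr)+\pi_\ell)\mathbb I-\nu\overline{\vr\,\DD\vu}\Big)\dt=\sum_k\overline\vr\,\widetilde\vg_k\,\D W_k .
\end{gather*}
It\^o's formula for the energy $\mathcal E_\ell=\int[\frac12\overline\vr|\widetilde\vu|^2+P(\overline\vr)]\dx$ of the filtered flow gives
\begin{equation}\label{resolved}
\D\mathcal E_\ell=\int\Big[-\Pi_\ell-\nu\overline{\vr\,\DD\vu}:\nabla\widetilde\vu+\frac12\sum_k\overline\vr|\widetilde\vg_k|^2\Big]\dx\dt+\sum_k\int\overline\vr\,\widetilde\vu\cdot\widetilde\vg_k\dx\,\D W_k .
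\end{equation}
Since $\av{\vr|\vu|^2}<\infty$, the random variable $\mathcal E_\ell$ is integrable and the stochastic integral is a martingale. By stationarity,
\begin{equation}\label{bal}
\av{\Pi_\ell}=\frac12\sum_k\av{\overline\vr|\widetilde\vg_k|^2}-\nu\av{\overline{\vr\,\DD\vu}:\nabla\widetilde\vu}.
\end{equation}

By the Cauchy--Schwarz inequality, \eqref{diss} and \eqref{grad},
\[
\nu\big|\av{\overline{\vr\,\DD\vu}:\nabla\widetilde\vu}\big|\le\nu\av{\vr|\DD\vu|^2}^{1/2}\av{\overline\vr|\nabla\widetilde\vu|^2}^{1/2}\le\frac1\ell\big(\nu\ep\av{\vr|\vu|^2}\big)^{1/2}.
\]
The fields $\vg_k$ are tangential, so their extensions are Lipschitz on $\R^d$. The variance of $\vg_k$ with respect to $\mu_x$ is at most its mean square deviation from $\vg_k(x)$. Therefore
\[
0\le\int\big[\vr|\vg_k|^2-\overline\vr|\widetilde\vg_k|^2\big]\dx\le\int\!\!\int_{\R^d}K_\ell(x-y)\vr(y)|\vg_k(y)-\vg_k(x)|^2\,\D y\dx\le C\ell^2\|\nabla\vg_k\|^2_{L^\infty}.
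\]
Inserting the last two estimates into \eqref{bal}, we arrive at
\[
|\av{\Pi_\ell}-\ep|\le C\ell^2+\frac1\ell\big(\nu\ep\av{\vr|\vu|^2}\big)^{1/2}.
\]
Statement (a) follows from Corollary \ref{C1}(a), and statement (b) follows from Proposition \ref{P61}.
\end{proof}

\appendix

\section{Auxiliary results}

\begin{Lemma}\label{A1}
Let $d\in\{2,3\}$ and $1\le\gamma\le2$. If $\vr\ge0$, $\int\vr\dx=1$ and $\vr^{\gamma/2}\in H^1(\OO)$, then
\[
\int\vr^{\gamma+2/d}\dx\le C\big(1+\|\nabla\vr^{\gamma/2}\|^2_{L^2}\big).
\]
\end{Lemma}

\begin{proof}
Let $w=\vr^{\gamma/2}$. Since $\|w\|_{L^1}\le1$, Poincar\'e's inequality gives $\|w\|^2_{H^1}\le C(1+\|\nabla w\|_{L^2}^2)$. If $d=3$, then
\[
\int w^2\vr^{2/3}\dx\le\|w\|_{L^6}^2\le C\|w\|_{H^1}^2 .
\]
If $d=2$, the embedding $W^{1,1}\subset L^2$ gives
\[
\|w^{1+1/\gamma}\|_{L^2}\le C\int\sqrt\vr\,(w+|\nabla w|)\dx\le C\|w\|_{H^1}.\qedhere
\]
\end{proof}

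\begin{Lemma}\label{A2}
Let $(Y_j)$ be a sequence of random elements of $L^1((0,T)\times\T^d)$ such that:
\begin{enumerate}[(a)]
\item for each trigonometric polynomial $\phi$, the laws of $t\mapsto\int_{\T^d}Y_j\phi\dx$ are tight on $L^1(0,T)$;
\item for each $h>0$ there are $Y_j'$ with $\limsup_j\E\|Y_j-Y_j'\|_{L^1}\le h$ and $\limsup_j\E\|\nabla Y_j'\|_{L^1}<\infty$.
\end{enumerate}
Then the laws of $(Y_j)$ are tight on $L^1((0,T)\times\T^d)$.
\end{Lemma}

\begin{proof}
Let $\Phi_M$ be the Fej\'er kernel on $\T^d$. By (a), the sequence $(\Phi_M*Y_j)_j$ is tight for each $M$. Moreover,
\[
\|Y_j-\Phi_M*Y_j\|_{L^1}\le2\|Y_j-Y_j'\|_{L^1}+\|\nabla Y_j'\|_{L^1}\int_{\T^d}|y|\Phi_M(y)\,\D y .
\]
By (b), $\limsup_j\E\|Y_j-\Phi_M*Y_j\|_{L^1}\to0$ as $M\to\infty$. Hence the set of laws of the $Y_j$ is totally bounded in the Prokhorov metric, and so it is tight.
\end{proof}

The last lemma collects standard facts.

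\begin{Lemma}\label{A3}
Let $[Y_j,W_j]$ be stationary, where $Y_j$ is progressively measurable with respect to a filtration for which $W_j$ is a Wiener process. Suppose that the laws of $Y_j$ are tight on $L^q_\loc([0,\infty);E)$, where $1\le q<\infty$ and $E$ is a separable Banach space continuously embedded in $L^1(\OO)$.

Then, along a subsequence and on a new probability space, there are copies of $[Y_j,W_j]$ that converge almost surely to a stationary pair $[Y,W]$. Any tight sequence of auxiliary random variables in a Polish space may be included in this convergence. The process $W$ is a Wiener process for the augmented filtration generated by $[Y,W]$.

If $h_j$ and $h$ are progressively measurable for the respective filtrations and $h_j\to h$ in $L^2(0,T;\ell^2)$ in probability for every $T$, then $\int_0^\infty\zeta h_j\,\D W_j\to\int_0^\infty\zeta h\,\D W$ in probability for every $\zeta\in C_c^\infty(0,\infty)$.
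\end{Lemma}

\begin{proof}
The almost sure convergence is given by the theorems of Prokhorov and Skorokhod. Time shifts and restrictions to $[0,t]$ are continuous on the path space. Therefore stationarity passes to the limit, and so does the independence of the increments of $W_j$ after time $t$ from the restriction of $[Y_j,W_j]$ to $[0,t]$. By \cite[Lemma 2.1]{DGT}, the processes $\int_0^\cdot\zeta h_j\,\D W_j$ converge to $\int_0^\cdot\zeta h\,\D W$ in $L^2(0,T)$ in probability. They are constant to the right of the support of $\zeta$, which gives the last claim.
\end{proof}

\end{document}
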